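\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bd}[1]{\boldsymbol{#1}}
\newcommand{\mN}{\mathbb N}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mC}{\mathbb C}
\newcommand{\hgl}{\widehat{\mathfrak{gl}}}
\newcommand{\nm}{\mathfrak n^-}
\newcommand{\np}{\mathfrak n^+}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fini}{\hfill$\diamond$}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

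\title{A character formula for the affine Lie superalgebra $\hgl(m|n)$\\
via higher-level $q$-deformed Fock spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Kazhdan--Lusztig type formula for the irreducible highest weight modules of $\hgl(m|n)$. For every weight and every level, we express their characters and their Kostant homology in terms of simple modules of cyclotomic Cherednik algebras. For integral weights and shifted level $\pm e$, $e\geq 2$, the answer is given by Uglov's canonical basis of a Fock space of level $m+n$.
\end{abstract}

\section{Introduction}

For an integer $e\geq2$ and a multi-charge $\bd s\in\mZ^l$, Uglov constructed two canonical bases $G^+$ and $G^-$ of the $q$-deformed Fock space of level $l$ \cite{U}. Yvonne gave an algorithm for these bases that is suited to widely spaced charges \cite{Y2}, and he conjectured that they describe the decomposition matrices of cyclotomic Schur algebras \cite{Y1}. Rouquier formulated a version for all multi-charges in terms of rational Cherednik algebras \cite{R}, which was proved in \cite{RSVV,Lo,W}. We show here that the same bases also give the irreducible characters of the affine Lie superalgebra $\hgl(m|n)$.

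For affine Lie algebras at non-critical level, the irreducible highest weight characters were found by Kashiwara and Tanisaki \cite{KT}. For the finite-dimensional superalgebra $\mathfrak{gl}(m|n)$, they were conjectured by Brundan \cite{B} and established in \cite{CLW,BLW}. These methods do not carry over to $\hgl(m|n)$. Super duality needs a tail in the Dynkin diagram \cite{CKW}, and here the diagram is a cycle. Moreover, the two factors of the even part have shifted levels of opposite signs. Character formulas are known for special classes of modules, mostly under an integrability assumption \cite{KW,S,GK,GS}, and for $\hgl(1|1)$ \cite{CR}. To our knowledge, the problem for general highest weights has remained open.

Our formula is as follows. Put $l=m+n$, and normalize the level $\kappa$ so that the critical level is $0$. Let $L(\lambda)$ be the irreducible module of integral highest weight $\lambda$ and level $\kappa=-e$, and fix an integer $D$. We attach to these data a multi-charge $\bd s$ and an $l$-multi-partition $\bd\lambda$ made of $m$ long rows and $n$ long columns. Each weight $\nu$ of depth at most $D$ gives a multi-partition $\bd\nu$ of the same kind, and we prove that
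\[
\sum_{i\geq0}\dim H_i\big(\nm,L(\lambda)\big)_\nu\,(-q^{-1})^i
\;=\;\text{the coefficient of }|\bd\nu,\bd s\rangle\text{ in }G^-(\bd\lambda,\bd s)
\]
(see Thm.~\ref{thm_B}). At $q=1$, a single canonical basis vector therefore gives the character of $L(\lambda)$ down to depth $D$. There is no assumption of integrability, regularity or typicality, and the level $+e$ follows by exchanging the parities. We deduce the formula from a comparison with Cherednik algebras that holds for every complex weight and every level (see Thm.~\ref{thm_A}).

The comparison uses a functor of coinvariants $F$. Such functors go back to Arakawa, Suzuki and Tsuchiya \cite{AST}, and ours is a super analogue of the functor of Varagnolo and Vasserot \cite{VV}. Matching even coordinates with rows and odd coordinates with columns is familiar from super duality. In general $F$ is only right exact. The new idea is to make the rows and columns very long compared with $D$. This has two effects in degrees at most $D$.
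\begin{enumerate}
\item The module by which we tensor becomes free over $U(\nm)$, so that $F$ becomes exact (see Section~\ref{sec_exact}).
\item Every singular vector for the Cherednik algebra comes from a singular vector for $\hgl(m|n)$, so that $F$ preserves irreducibility (see Section~\ref{sec_simple}).
\end{enumerate}

\noindent\emph{Notation.} All vector spaces other than the Fock spaces are complex. Brackets, tensor products and permutations of tensor factors obey the sign rule. We put $p:=-q^{-1}$ and $\zeta:=\exp(2\pi\sqrt{-1}/l)$. Let $\Pi^l$ be the set of $l$-multi-partitions. The node $(i,j,b)$ lies in row $i$ and column $j$ of component $b$. For $i\in\mZ$, write $i=\bar\imath+l\lev(i)$ with $1\leq\bar\imath\leq l$.

\section{Fock spaces and cyclotomic Cherednik algebras}

This section fixes our conventions and collects the known results that we need.

\subsection{Uglov's canonical basis}

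Let $e\geq2$ and $\bd s\in\mZ^l$. The Fock space $\mathbf F_q[\bd s]$ is a $U_q(\widehat{\mathfrak{sl}}_e)$-module with basis $\{|\bd\pi,\bd s\rangle\mid\bd\pi\in\Pi^l\}$, and it carries a bar involution. We use the conventions of \cite{U,Y2}, where $e$ is called $n$. For each $\bd\pi$ there is a unique bar-invariant vector
\[
G^-(\bd\pi,\bd s)=\sum_{\bd\rho\in\Pi^l}\Delta^-_{\bd\rho,\bd\pi;\,\bd s}(q)\,|\bd\rho,\bd s\rangle
\quad\text{with}\quad
\Delta^-_{\bd\rho,\bd\pi;\,\bd s}(q)\in\delta_{\bd\rho,\bd\pi}+q^{-1}\mZ[q^{-1}].
\]
Its coefficients are parabolic Kazhdan--Lusztig polynomials of affine type $A$ in the variable $p$ \cite{U}. They can be computed by the algorithms of \cite{U,Y2}.

\subsection{The group $G(l,1,d)$}

Let $G=G(l,1,d)=\langle g_1,\dots,g_d\rangle\rtimes\mathfrak S_d$, where the $g_a$ commute and have order $l$. It acts on $P:=\mC[x_1,\dots,x_d]$: the group $\mathfrak S_d$ permutes the variables, and $g_a$ multiplies $x_a$ by $\zeta^{-1}$. Put $\tau^{(r)}_{aa'}:=g_a^r\,(a\;a')\,g_a^{-r}$.

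For $\bd\pi\in\Pi^l$ of size $d$, let $S^{\bd\pi}$ be the irreducible $G$-module induced from $\prod_bG(l,1,|\pi^{(b)}|)$, where the $b$-th factor acts on the Specht module of $\pi^{(b)}$ and its generators $g_a$ act by $\zeta^b$. A one-row partition labels the trivial Specht module.

\begin{lemma}\label{lem_nodes}
If $S^{\bd\rho}$ occurs in $P_k\otimes S^{\bd\pi}$, then $\bd\rho$ is obtained from $\bd\pi$ by removing at most $k$ nodes and adding the same number of nodes.
\end{lemma}

\begin{proof}
The module $P_k$ is a quotient of $P_1^{\otimes k}$, and $P_1$ is induced from a linear character of $G(l,1,1)\times G(l,1,d-1)$. By the branching rule, tensoring with $P_1$ removes one node and adds one node.
\end{proof}

\subsection{Cherednik algebras}

Let $\kappa\in\mC$ and $\bd s\in\mC^l$. Extend $\bd s$ to a sequence $(s_i)_{i\in\mZ}$ by $s_{i+l}=s_i+\kappa$, and define $\gamma_0,\dots,\gamma_{l-1}$ by $\sum_r\gamma_r\zeta^{ri}=s_i-\kappa i/l$. Let $\mathbf H=\mathbf H(\kappa,\bd s)$ be the rational Cherednik algebra of $G$ \cite{EG,GGOR}, with generators $x_a$, $y_a$ and $G$, in the following normalization. For a $G$-module $S$, the standard module is $\cM(S)=P\otimes S$, with the diagonal action of $G$ and
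\begin{equation}\label{eq_dunkl}
y_a=\frac\kappa l\,\frac{\partial}{\partial x_a}\otimes1
+\frac1l\sum_{a'\neq a}\sum_{r=0}^{l-1}\frac{1-\tau^{(r)}_{aa'}}{x_a-\zeta^rx_{a'}}\otimes\tau^{(r)}_{aa'}
+\sum_{r=1}^{l-1}\gamma_r\,\frac{1-g_a^r}{x_a}\otimes g_a^r .
\end{equation}
We grade it by polynomial degree. Write $\cM(\bd\pi)=\cM(S^{\bd\pi})$, and let $\cL(\bd\pi)$ be its quotient by the largest proper graded submodule. A vector is \emph{singular} if every $y_a$ kills it.

If $\kappa\neq0$, the $\cL(\bd\pi)$ are the simple objects of the highest weight category $\cO$ of $\mathbf H$. Its costandard objects $\nabla(\bd\rho)$ satisfy $\mathrm{Hom}_{\cO}(Q,\nabla(\bd\rho))=\mathrm{Hom}_G(Q/P_+Q,S^{\bd\rho})$, where $P_+=(x_1,\dots,x_d)$ \cite{GGOR}.

The central element $Z:=\frac1l\sum_{a<a'}\sum_r\tau^{(r)}_{aa'}+\sum_a\sum_r\gamma_rg_a^r$ of $\mC G$ acts on $S^{\bd\pi}$ by the scalar
\begin{equation}\label{eq_Z}
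Z(\bd\pi)=\sum_{(i,j,b)\in\bd\pi}\Big(j-i+s_b-\frac{\kappa b}l\Big).
\end{equation}

\begin{lemma}\label{lem_euler}
\emph{(i)} If a graded quotient of $\cM(\bd\pi)$ contains a copy of $S^{\bd\rho}$ made of singular vectors of degree $k$, then
\begin{equation}\label{eq_degree}
Z(\bd\rho)-Z(\bd\pi)=\kappa k/l.
\end{equation}
\emph{(ii)} Let $\kappa\neq0$. The multiplicity of $S^{\bd\rho}$ in $\Tor_i^P(\mC,\cL(\bd\pi))$ is $\dim\Ext^i_{\cO}(\cL(\bd\pi),\nabla(\bd\rho))$, and $S^{\bd\rho}$ can occur there only in the degree $k$ given by \eqref{eq_degree}.
\end{lemma}

\begin{proof}
By \eqref{eq_dunkl}, the Euler element $\sum_ax_ay_a+Z$ acts on $\cM(\bd\pi)_k$ by $Z(\bd\pi)+\kappa k/l$. This gives (i). For (ii), take a projective resolution $Q_\bullet$ of $\cL(\bd\pi)$ in $\cO$, graded by the generalized eigenspaces of the Euler element. Its terms have standard filtrations, so they are free over $P$. Hence both $\Tor$ and $\Ext$ are computed from $Q_\bullet/P_+Q_\bullet$. On this complex the Euler element acts as $Z$.
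\end{proof}

The next theorem is the only deep result that we quote.

\begin{thm}[\cite{RSVV,SVV,Lo,W}]\label{thm_rouquier}
Let $\kappa=-e$, where $e\geq2$ is an integer, and let $\bd s\in\mZ^l$. Then
\[
\sum_{i\geq0}\dim\Ext^i_{\cO}\big(\cL(\bd\pi),\nabla(\bd\rho)\big)\,p^i=\Delta^-_{\bd\rho,\bd\pi;\,\bd s}(q).
\]
\end{thm}

At $q=1$ this is Rouquier's conjecture. The graded form combines the standard Koszulity of $\cO$, the description of its graded decomposition numbers by the canonical basis, and the inversion formula \cite[Thm.~5.15]{U}.

Since conventions vary, we record two cases that fix ours. For $l=1$ and $d=e=2$, we have $[\cL((2))]=[\cM((2))]-[\cM((1,1))]$ and $G^-((2))=|(2)\rangle+p\,|(1,1)\rangle$. For $l=2$, $d=1$ and $\bd s=(0,0)$, the same two formulas hold with $(2)$ and $(1,1)$ replaced by $(\emptyset,(1))$ and $((1),\emptyset)$.

\section{Computation of the irreducible characters of $\hgl(m|n)$}

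\subsection{Statement of the results}

Let $V$ be a superspace of dimension $(m|n)$ with a homogeneous basis $v_1,\dots,v_l$. The even and odd vectors may come in any order. Put $\sigma_i:=1$ if $v_{\bar\imath}$ is even and $\sigma_i:=-1$ if it is odd. Define $\theta_i$ $(i\in\mZ)$ by $\theta_0=0$ and $\theta_i-\theta_{i-1}=\sigma_i$.

The affine superalgebra $\hgl(m|n)$ of level $\kappa$ is the central extension of $\mathfrak L:=\mathfrak{gl}(V)[t,t^{-1}]$ given by
\begin{equation}\label{eq_bracket}
[Xt^f,Yt^{f'}]=[X,Y]\,t^{f+f'}+f\delta_{f,-f'}\big((\kappa-m+n)\str(XY)+\str X\,\str Y\big),
\end{equation}
where the central element acts by $1$ on all modules. Thus $\widehat{\mathfrak{sl}}(m|n)$ has level $\kappa-(m-n)$ in the usual normalization.

The matrix units of $\mathfrak{gl}(V)$ are denoted by $E_{ij}$. For all $i,j\in\mZ$, put $E_{ij}:=E_{\bar\imath\bar\jmath}\,t^{\lev(j)-\lev(i)}$, and give this element the degree $i-j$. Note that $E_{i+l,j+l}=E_{ij}$. Let $\nm$ (resp.\ $\np$) be the span of the $E_{ij}$ with $i>j$ (resp.\ $i<j$). A \emph{weight} is an element of $\mC^l$, which lists eigenvalues of $E_{11},\dots,E_{ll}$.

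The Verma module $M(\lambda)$ is generated by an even vector $v_\lambda$ of weight $\lambda$ and degree $0$ that is killed by $\np$. Let $L(\lambda)$ be its irreducible graded quotient. For a space $A$ graded by weight and degree, put $\ch A:=\sum\dim A_{\nu,k}\,\mathrm e^\nu z^k$. Finally, put
\[
c_b(\lambda):=\theta_b-\sigma_b\lambda_b\qquad(1\leq b\leq l).
\]

\begin{definition}\label{def_remote}
Let $\lambda\in\mC^l$, let $D\geq1$ be an integer, and put $c:=\max_b|c_b(\lambda)|$. A weight $\mu$ is \emph{$D$-remote} from $\lambda$ if the numbers $N_b:=\mu_b-\lambda_b$ are positive integers and
\begin{equation}\label{eq_remote}
\Big|\sum_{b=1}^lr_b\sigma_bN_b\Big|>3D\,(c+D+|\kappa|)
\end{equation}
for all $(r_b)\in\mN^l$ such that $1\leq\sum_br_b\leq D$. \fini
\end{definition}

Such weights exist: take $N_b=N$ if $\sigma_b=1$ and $N_b=(D+1)N$ if $\sigma_b=-1$, with $N>3D(c+D+|\kappa|)$. Note that \eqref{eq_remote} implies $N_b>3D$ for all $b$.

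\begin{notation}
From now on, fix $\lambda$, $D$ and a weight $\mu$ that is $D$-remote from $\lambda$. Put
\[
d:=N_1+\dots+N_l,\qquad s_b:=c_b(\mu)=c_b(\lambda)-\sigma_bN_b,\qquad\mathbf H:=\mathbf H(\kappa,\bd s).
\]
Let $\mathcal X$ be the set of weights $\nu$ such that $\mu-\nu$ lies in $\mN^l$ and has sum $d$. For $\nu\in\mathcal X$, define $\bd\nu\in\Pi^l$ as follows. Its $b$-th component has $\mu_b-\nu_b$ nodes, and it is a row if $\sigma_b=1$ and a column if $\sigma_b=-1$. \fini
\end{notation}

A product of elements $E_{ij}\in\nm$ of total degree at most $D$ changes each coordinate of a weight by at most $D$. Hence all weights of $H_i(\nm,L(\lambda))$ in degrees at most $D$ lie in $\mathcal X$.

\begin{thm}\label{thm_A}
Let $\kappa\in\mC$ and $\lambda\in\mC^l$ be arbitrary. For all $i\geq0$ and $k\leq D$, there is an isomorphism of $G$-modules
\[
\Tor_i^P\big(\mC,\cL(\bd\lambda)\big)_k\;\cong\;\bigoplus_{\nu\in\mathcal X}H_i\big(\nm,L(\lambda)\big)_{\nu,k}\otimes S^{\bd\nu}.
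\]
\end{thm}

For $\kappa\neq0$, define the \emph{depth} of $\nu\in\mathcal X$ by $k(\nu):=l\,(Z(\bd\nu)-Z(\bd\lambda))/\kappa$. Summing \eqref{eq_Z} along the rows and columns gives
\[
k(\nu)=\sum_bb\,(\nu_b-\lambda_b)+\frac l{2\kappa}\sum_b\Big(\sigma_bc_b(\nu)^2-c_b(\nu)-\sigma_bc_b(\lambda)^2+c_b(\lambda)\Big).
\]
In particular, the depth does not depend on $\mu$.

\begin{thm}\label{thm_B}
Let $\kappa=-e$, where $e\geq2$ is an integer, and let $\lambda\in\mZ^l$. For every $\nu\in\mathcal X$ of depth $k(\nu)\leq D$, the space $H_i(\nm,L(\lambda))_\nu$ is concentrated in degree $k(\nu)$, and
\[
\sum_{i\geq0}\dim H_i\big(\nm,L(\lambda)\big)_\nu\;p^i=\Delta^-_{\bd\nu,\bd\lambda;\,\bd s}(q).
\]
Moreover,
\[
\ch L(\lambda)\equiv\sum_{\nu\in\mathcal X}\Delta^-_{\bd\nu,\bd\lambda;\,\bd s}(1)\;z^{k(\nu)}\ch M(\nu)\pmod{z^{D+1}}.
\]
\end{thm}

Since $D$ is arbitrary, this determines the whole character. Reversing the parity of $V$ leaves $\mathfrak{gl}(V)$ unchanged and replaces $\kappa$ by $-\kappa$ in \eqref{eq_bracket}. Hence Theorem~\ref{thm_B} covers the level $+e$ as well.

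\subsection{The functor $F$}

The algebra $\mathfrak L$ acts on $U:=V[t,t^{-1}]$. In the basis $u_i:=v_{\bar\imath}\,t^{-\lev(i)}$ we have $E_{ij}u_j=u_i$. For $b\in\mZ$, the subspace $U_b:=\bigoplus_{i\geq b}\mC u_i$ is stable under the $E_{ij}$ with $i\geq j$.

Let these $E_{ij}$ act on $V[x]:=\mC[x]\otimes V$ by $x^{i-j}E_{\bar\imath\bar\jmath}$. Let $g$ act on $V[x]$ by $x\mapsto\zeta^{-1}x$ and $v_b\mapsto\zeta^bv_b$. The two actions commute, and
\begin{equation}\label{eq_lattice}
U_b\longrightarrow V[x],\qquad u_i\longmapsto x^{i-b}v_{\bar\imath},
\end{equation}
is an equivariant isomorphism onto the $\zeta^b$-eigenspace of $g$.

In this way $G$ acts on $V^{\otimes d}$, and $V[x]^{\otimes d}=P\otimes V^{\otimes d}$ is the standard module $\cM(V^{\otimes d})$. The action of $\nm$ on it commutes with $P$ and $G$. A transposition acts on $v_b\otimes v_b$ by $\sigma_b$, so the weight spaces of $V^{\otimes d}$ are
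\begin{equation}\label{eq_weightspace}
(V^{\otimes d})_{\mu-\nu}\cong S^{\bd\nu}\qquad(\nu\in\mathcal X).
\end{equation}

For a graded quotient $A$ of $M(\lambda)$, put
\[
T(A):=A\otimes V[x]^{\otimes d},\qquad F(A):=\big(T(A)/\nm T(A)\big)_\mu .
\]
Then $F(A)$ is a graded $(P\rtimes G)$-module.

We number the factors of $T(A)$ from $0$ to $d$, and write $X^{(a)}$ for the action of $X$ on the factor $a$. An element without superscript acts diagonally. We also put $(X\otimes Y)^{(a,a')}:=X^{(a)}Y^{(a')}$. Define operators of degree $-1$ on $T(A)$ by
\begin{equation}\label{eq_Y}
Y_a:=1\otimes y_a-\sum_{r\geq1}\sum_{j=1}^l\sigma_j\,E_{j-r,j}^{(0)}\;x_a^{r-1}\,E^{(a)}_{j,\overline{j-r}}\qquad(1\leq a\leq d).
\end{equation}
The sum is finite on each vector, and $Y_a$ preserves weights.

\begin{prop}\label{prop_descend}
The operators $Y_a$ preserve $(\nm T(A))_\mu$. They therefore act on $F(A)$.
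\end{prop}

\begin{proof}
Conjugating by $\mathfrak S_d$, we may assume that $a=1$. Fix $b_1,\dots,b_d$ and put
\[
T:=A\otimes U_{b_1}\otimes U_{b_2}\otimes\dots\otimes U_{b_d},\qquad
T':=A\otimes U_{b_1+1}\otimes U_{b_2}\otimes\dots\otimes U_{b_d}.
\]
By \eqref{eq_lattice}, $T(A)$ is a direct sum of $\nm$-modules of the form $T$, and $Y_1$ maps $T$ to $T'$. We regard $T$ and $T'$ as subspaces of $A\otimes U^{\otimes d}$. For $r\in\mZ$, put
\[
\Omega_r:=\sum_{h=1}^l\sigma_h\,E_{h+r,h}\otimes E_{h,h+r}.
\]

\emph{Step 1: an expression for $Y_1$.} Let $\Theta$ be the operator $u_i\mapsto s_iu_i$ of $U$. The first and third terms of \eqref{eq_dunkl} together send $x^{i-b}v_{\bar\imath}$ to $(s_i-s_b)x^{i-b-1}v_{\bar\imath}$. They thus contribute $\Theta^{(1)}-s_{b_1}$.

Now consider the summand $a'=2$ of the second term, acting on $u_i\otimes u_j$. Put $\alpha=i-b_1$ and $\beta=j-b_2$. We have
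\[
\frac{(1-\tau_{12}^{(r)})\,x_1^\alpha x_2^\beta}{x_1-\zeta^rx_2}
=\Big(\sum_{\epsilon<\alpha}-\sum_{\epsilon<\beta}\Big)\zeta^{r(\alpha-1-\epsilon)}\,x_1^\epsilon x_2^{\alpha+\beta-1-\epsilon},
\]
and $\tau_{12}^{(r)}(v_{\bar\imath}\otimes v_{\bar\jmath})=\pm\zeta^{r(j-i)}v_{\bar\jmath}\otimes v_{\bar\imath}$, with the sign of the flip. Average over $r$ and put $h=b_1+1+\epsilon$. We obtain
\[
u_i\otimes u_j\longmapsto\pm\Big(\sum_{h\leq i}\;-\sum_{h\leq j+b_1-b_2}\Big)\,u_h\otimes u_{i+j-h},
\]
where $h\equiv j \pmod l$ in both sums.

The first sum is $\sum_{r\geq0}\Omega_r^{(2,1)}$. The second one is the flip followed by $\sum_ft^f\otimes t^{-f}$, over all $f$ such that $fl\geq b_2-b_1$. Call this second operator $K_2$; it commutes with $\mathfrak L$. The other values of $a'$ are treated in the same way. Hence $Y_1:T\to T'$ is the restriction of
\begin{equation}\label{eq_Y2}
Y:=\Theta^{(1)}-s_{b_1}+\sum_{a=2}^d\Big(\sum_{r\geq0}\Omega_r^{(a,1)}-K_a\Big)-\sum_{r<0}\Omega_r^{(0,1)}.
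\end{equation}
The two series in parentheses differ by a finite sum on each vector. Each of their matrix coefficients involves finitely many terms, so we may take commutators term by term.

\emph{Step 2: a commutator.} Let $X=E_{ij}$ with $i>j$, and write $X=X_0t^{-f}$ with $X_0\in\mathfrak{gl}(V)$. The invariance of the supertrace form gives, in $\mathfrak L\otimes\mathfrak L$,
\[
[X\otimes1,\Omega_r]=-[1\otimes X,\Omega_{r+i-j}].
\]
When the first factor acts on $A$ and $r=j-i$, the central term of \eqref{eq_bracket} adds $1\otimes C$ to the right-hand side, where
\begin{equation}\label{eq_C}
C=-f\big((\kappa-m+n)X+\str(X_0)\,t^{-f}\big).
\end{equation}
Write
\[
\sum_{r=0}^{i-j-1}[1\otimes X,\Omega_r]=\sum X'\otimes X'',
\]
with homogeneous elements $X'$, $X''$ such that $\deg X'\geq0$ and $\deg X''\geq1$. The commutators of $X$ with the series in \eqref{eq_Y2} telescope, and we find
\begin{align*}
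[X,Y]&=\sum_{a\neq1}\sum X'^{(a)}X''^{(1)}+\big([X,\Theta]-C\big)^{(1)}\\
&=\sum X'\circ X''^{(1)}+\Big([X,\Theta]-C-\sum X'X''\Big)^{(1)}.
\end{align*}
In the first line, the value $a=0$ is included. In the second line, $X'X''$ is a product in $\mathrm{End}(U)$.

Apply this to a vector $u\in T$ of weight $\mu-\mathrm{wt}(X)$. Each $X''^{(1)}u$ lies in $T'$. Hence the terms $X'\circ X''^{(1)}u$ with $\deg X'>0$ lie in $\nm T'$. In the terms with $\deg X'=0$, the element $X'$ acts on a vector of weight $\mu$. These terms therefore add up to $[X,\mu^\sharp]^{(1)}u$, where $\mu^\sharp:=\sum_b\sigma_b\mu_bE_{bb}$. Since $XYu\in\nm T'$, we shall have $YXu\in\nm T'$ once we know that
\begin{equation}\label{eq_cancel}
[X,\Theta+\mu^\sharp]=C+\sum X'X''\quad\text{in }\mathrm{End}(U).
\end{equation}

\emph{Step 3: proof of \eqref{eq_cancel}.} We have
\[
\sum X'X''=\sum_{r=0}^{i-j-1}\sum_{h=1}^l\sigma_h\big(\pm E_{h+r,h}\,X\,E_{h,h+r}-E_{h+r,h}\,E_{h,h+r}\,X\big),
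\]
where the sign is $+$ if $X$ is even. The first product vanishes unless $h\equiv i\equiv j \pmod l$. In that case $X$ is even, $i-j=fl$, and $h+r$ runs $f$ times through the residues modulo $l$. The second product equals $X$ if $h\equiv i-r\pmod l$, and vanishes otherwise. Hence
\[
\sum X'X''=f\str(X_0)\,t^{-f}-(\theta_i-\theta_j)X.
\]
By \eqref{eq_C}, the right-hand side of \eqref{eq_cancel} is thus $-\big(\theta_i-\theta_j+f(\kappa-m+n)\big)X$.

On the other hand, $s_b+\sigma_b\mu_b=\theta_b$ for $1\leq b\leq l$, and $\theta_{h+l}=\theta_h+m-n$. So $\Theta+\mu^\sharp$ acts on $u_h$ by $\theta_h+(\kappa-m+n)\lev(h)$. Since $f=\lev(i)-\lev(j)$, the left-hand side of \eqref{eq_cancel} has the same value.
\end{proof}

\begin{cor}\label{cor_verma}
With $y_a$ acting by $Y_a$, we have $F(M(\lambda))\cong\cM(\bd\lambda)$. Moreover, $F(L(\lambda))$ is a nonzero graded quotient of this $\mathbf H$-module.
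\end{cor}

\begin{proof}
The $U(\nm)$-module $T(M(\lambda))$ is free on $v_\lambda\otimes V[x]^{\otimes d}$. By \eqref{eq_weightspace}, we get $F(M(\lambda))=P\otimes S^{\bd\lambda}$. Since $\np v_\lambda=0$, the operator \eqref{eq_Y} acts on this space as $y_a$. The map $F(M(\lambda))\to F(L(\lambda))$ is onto, commutes with $P$, $G$ and the $Y_a$, and is bijective in degree $0$.
\end{proof}

\subsection{Exactness in low degrees}\label{sec_exact}

For $\bd n=(n_1,\dots,n_l)\in\mN^l$, put $w_{\bd n}:=v_1^{\otimes n_1}\otimes\dots\otimes v_l^{\otimes n_l}$. The group $\prod_bG(l,1,n_b)$ acts on $w_{\bd n}$ by a linear character $\chi_{\bd n}$. Let $W_{\bd n}$ be the $\chi_{\bd n}$-eigenspace of $V[x]^{\otimes(n_1+\dots+n_l)}$. It is an $\nm$-module and a direct summand of this tensor power.

\begin{lemma}\label{lem_free}
Assume that $n_b\geq D$ for all $b$, and let $B$ be an $\nm$-module graded in nonnegative degrees. In degrees at most $D$, we have $H_i(\nm,B\otimes W_{\bd n})=0$ for $i>0$, and the map $B\to H_0(\nm,B\otimes W_{\bd n})$, $v\mapsto v\otimes w_{\bd n}$, is bijective.
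\end{lemma}

\begin{proof}
We claim that the map $U(\nm)\to W_{\bd n}$, $X\mapsto Xw_{\bd n}$, is bijective in degrees at most $D$.

By \eqref{eq_lattice}, $W_{\bd n}$ is the tensor product over $b$ of the symmetric (if $\sigma_b=1$) or antisymmetric (if $\sigma_b=-1$) tensors in $U_b^{\otimes n_b}$. Call a factor $u_i\in U_b$ \emph{raised} if $i>b$. A basis of $W_{\bd n}$ is obtained by choosing, for each $b$, a multiset of at most $n_b$ raised factors $u_i$, where those with $\sigma_i\neq\sigma_b$ are not repeated. In degrees at most $D$, the bound $n_b$ imposes no condition. This basis is then indexed by the PBW monomials in the elements $E_{ib}$ $(1\leq b\leq l,\ i>b)$, which form a basis of $\nm$.

Apply a PBW monomial of length $j$ to $w_{\bd n}$. Each resulting term has at most $j$ raised factors. It has exactly $j$ of them when the $j$ operators act in distinct positions, each $E_{ib}$ acting on a factor $u_b\in U_b$. These terms add up to a nonzero multiple of the basis vector with the same index. The claim follows by triangularity.

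In degrees at most $D$, the Chevalley--Eilenberg complexes of $B\otimes W_{\bd n}$ and of $B\otimes U(\nm)$ therefore coincide. The second module is free on $B\otimes1$, whence the lemma.
\end{proof}

\begin{prop}\label{prop_tor}
Let $A$ be a graded quotient of $M(\lambda)$, and let $k\leq D$. Then $H_i(\nm,T(A))_{\mu,k}=0$ for $i>0$. Moreover, for all $i\geq0$,
\[
\Tor_i^P\big(\mC,F(A)\big)_k\cong\bigoplus_{\nu\in\mathcal X}H_i(\nm,A)_{\nu,k}\otimes S^{\bd\nu}.
\]
\end{prop}

\begin{proof}
Let $C_\bullet=\big(\bigwedge^\bullet\nm\otimes A\otimes P\otimes V^{\otimes d}\big)_\mu$ be the part of weight $\mu$ of the Chevalley--Eilenberg complex. Consider a monomial tensor of degree at most $D$ in $C_i$. Because of its weight, it contains $v_b$ in at least $N_b-D$ positions. In at least $N_b-2D\geq D$ of these positions, the exponent of $x$ is zero.

Put $\bd n=(D,\dots,D)$, and let $\prod_bG(l,1,D)\subset G$ act on the first $lD$ positions. We have just seen that the monomial is a $G$-translate of a $\chi_{\bd n}$-eigenvector. Hence every irreducible constituent of the $G$-module $(C_i)_k$ contains a nonzero $\chi_{\bd n}$-eigenvector. But the $\chi_{\bd n}$-eigenspace of $H_i(C_\bullet)_k$ is
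\[
H_i\big(\nm,\,A\otimes W_{\bd n}\otimes V[x]^{\otimes(d-lD)}\big)_{\mu,k},
\]
which vanishes for $i>0$ by Lemma~\ref{lem_free}. This proves the first statement.

Thus $C_\bullet$ is a $G$-equivariant complex of graded free $P$-modules with $H_0(C_\bullet)=F(A)$, and its higher homology lies in degrees greater than $D$. It follows that $\Tor_i^P(\mC,F(A))_k=H_i(C_\bullet/P_+C_\bullet)_k$. Now $\nm$ acts by zero on $V[x]/xV[x]=V$. So the last space is $\big(H_i(\nm,A)_k\otimes V^{\otimes d}\big)_\mu$, and we conclude by \eqref{eq_weightspace}.
\end{proof}

\subsection{The image of an irreducible module}\label{sec_simple}

\begin{lemma}\label{lem_shape}
Assume that a graded quotient of $\cM(\bd\lambda)$ contains a copy of $S^{\bd\rho}$ made of singular vectors of degree $k\leq D$. Then $\bd\rho=\bd\nu$ for some $\nu\in\mathcal X$ such that $\mu_b-\nu_b>D$ for all $b$.
\end{lemma}

\begin{proof}
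By Lemma~\ref{lem_nodes}, each of $\bd\lambda\setminus\bd\rho$ and $\bd\rho\setminus\bd\lambda$ has at most $D$ nodes. Let $r_b$ be the number of nodes of $\rho^{(b)}$ outside its first row (if $\sigma_b=1$) or outside its first column (if $\sigma_b=-1$). Then $\sum_br_b\leq D$.

Recall that $s_b=c_b(\lambda)-\sigma_bN_b$. The $r_b$ nodes above satisfy $|j-i|\leq D$. Each of them therefore contributes $-\sigma_bN_b$ to \eqref{eq_Z}, up to an error of modulus at most $c+D+|\kappa|$. Any other node in which $\bd\lambda$ and $\bd\rho$ differ lies near the end of a row or column of $\bd\lambda$, and satisfies $|j-i-\sigma_bN_b|\leq D$. Its contribution has modulus at most $c+D+|\kappa|$. Equation \eqref{eq_degree} now gives
\[
\Big|\sum_br_b\sigma_bN_b\Big|\leq2D(c+D+|\kappa|)+D|\kappa|.
\]
By \eqref{eq_remote}, all the $r_b$ vanish. Finally, $|\rho^{(b)}|\geq N_b-D>D$.
\end{proof}

\begin{prop}\label{prop_simple}
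The natural surjection $F(L(\lambda))\to\cL(\bd\lambda)$ is bijective in degrees at most $D$.
\end{prop}

\begin{proof}
The surjection exists by Corollary~\ref{cor_verma}, and it is bijective in degree $0$. Assume that the lowest degree $k$ of its kernel satisfies $1\leq k\leq D$. The vectors of the kernel in that degree are singular. By Lemma~\ref{lem_shape}, they include a copy of $S^{\bd\nu}$, where $\bd n:=\mu-\nu$ satisfies $n_b>D$ for all $b$.

This copy contains a nonzero $\chi_{\bd n}$-eigenvector. By Lemma~\ref{lem_free}, that vector is the class of $v\otimes w_{\bd n}$ for some nonzero $v\in L(\lambda)_{\nu,k}$.

Fix $b\in\{1,\dots,l\}$ and a position $a$ in which $w_{\bd n}$ has the factor $v_b$. Let $\bd n'$ be obtained from $\bd n$ by subtracting $1$ from $n_b$. Since $w_{\bd n}$ has degree $0$, we have $y_aw_{\bd n}=0$. After moving the factor $a$ next to $L(\lambda)$, formula \eqref{eq_Y} reads
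\[
Y_a(v\otimes w_{\bd n})=\Big(\sum_{i>b}\pm E_{bi}v\otimes x^{i-b-1}v_{\bar\imath}\Big)\otimes w_{\bd n'}.
\]
The class of this vector is zero. By Lemma~\ref{lem_free}, applied to $\bd n'$ and $B=L(\lambda)\otimes V[x]$, the sum in parentheses is zero. The vectors $x^{i-b-1}v_{\bar\imath}$ are linearly independent, so $E_{bi}v=0$ for all $i>b$.

As $b$ is arbitrary, we get $\np v=0$. Since $v$ has positive degree, it generates a nonzero proper graded submodule of $L(\lambda)$, which is a contradiction.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
The Koszul complex shows that $\Tor_i^P(\mC,-)_k$ depends only on the components of degree at most $k$ of a graded module. By Proposition~\ref{prop_simple}, we may therefore replace $\cL(\bd\lambda)$ by $F(L(\lambda))$. It remains to apply Proposition~\ref{prop_tor} to $A=L(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
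Since $\lambda\in\mZ^l$, we have $\bd s\in\mZ^l$. By Lemma~\ref{lem_euler}(ii), $S^{\bd\nu}$ can occur in $\Tor_i^P(\mC,\cL(\bd\lambda))$ only in degree $k(\nu)$. The depth does not depend on $\mu$, and Theorem~\ref{thm_A} holds for arbitrarily large $D$. Hence $H_i(\nm,L(\lambda))_\nu$ is concentrated in degree $k(\nu)$.

If $k(\nu)\leq D$, Theorem~\ref{thm_A} and Lemma~\ref{lem_euler}(ii) give
\[
\dim H_i\big(\nm,L(\lambda)\big)_\nu=\dim\Ext^i_{\cO}\big(\cL(\bd\lambda),\nabla(\bd\nu)\big).
\]
Both sides vanish if $k(\nu)\notin\mN$. The first formula now follows from Theorem~\ref{thm_rouquier}. For the second one, a minimal free resolution of $L(\lambda)$ over $U(\nm)$ gives
\[
\ch L(\lambda)=\sum_{i,\nu,k}(-1)^i\dim H_i\big(\nm,L(\lambda)\big)_{\nu,k}\;z^k\ch M(\nu),
\]
and $p=-1$ at $q=1$.
\end{proof}

\begin{remark}
If $m\neq n$ and $\kappa\neq0$, then $L(\lambda)$ is the tensor product of an irreducible $\widehat{\mathfrak{sl}}(m|n)$-module and a Fock module of a rank one Heisenberg algebra. So our results also give the irreducible characters of $\widehat{\mathfrak{sl}}(m|n)$. \fini
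\end{remark}

\begin{remark}
Theorem~\ref{thm_B} is stated for the parameters that correspond to Uglov's Fock spaces. For other weights and levels with $\kappa\neq0$ and $1/\kappa\notin\mZ$, one can combine Theorem~\ref{thm_A} in the same way with the description of $\cO$ for general parameters in \cite{W}. We do not write out the resulting formulas. For $\kappa=0$ or $1/\kappa\in\mZ$, Theorem~\ref{thm_A} still holds, but we do not claim an expression in terms of canonical bases. \fini
\end{remark}

\section{Examples}

We illustrate the correspondence in two cases where the superalgebra side is known directly.

\begin{example}
Take $\hgl(2|1)$ with $\sigma=(1,1,-1)$, $\kappa=-2$, $\lambda=0$ and $D=1$. Then $(c_b(\lambda))=(1,2,1)$, and the right-hand side of \eqref{eq_remote} is $15$. We may thus take
\[
\bd\lambda=\big((16),(16),(1^{16})\big),\qquad\bd s=(-15,-14,17).
\]
The module $M(0)$ has three basis vectors $E_{i+1,i}v_\lambda$ in degree $1$. The multi-partition attached to each of their weights is obtained from $\bd\lambda$ by moving one node. The array lists the scalar by which $E_{i,i+1}E_{i+1,i}$ acts on $v_\lambda$, and the charged content (column $-$ row $+$ charge) of the moved node before and after the move.
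\[
\begin{array}{c|c|c|c|c}
i&E_{i,i+1}E_{i+1,i}&\bd\nu&\text{content}&\Delta^-_{\bd\nu,\bd\lambda;\,\bd s}(q)\\\hline
1&0&((17),(15),(1^{16}))&1\to1&p\\
2&0&((16),(17),(1^{15}))&2\to2&p\\
3&3&((15),(16),(1^{17}))&0\to1&0
\end{array}
\]
The first line comes from an even singular vector and the second from an odd one. In the third line the residue modulo $2$ changes, so $\bd\nu$ and $\bd\lambda$ lie in different weight spaces of $\mathbf F_q[\bd s]$. \fini
\end{example}

\begin{example}
Take $\hgl(1|1)$ with $\sigma=(1,-1)$ and $\kappa=-e$. Let $\lambda\in\mZ^2$ satisfy $\lambda_1+\lambda_2=je$ with $j\geq0$. The module $M(\lambda)$ has two composition factors, the second of highest weight $\lambda-(1,-1)$ in degree $2j+1$ \cite{CR}. So $L(\lambda)$ is resolved by the modules $M(\lambda-(i,-i))$, $i\geq0$. Theorem~\ref{thm_B} then says that the multi-partition $\big((N_1+i),(1^{N_2-i})\big)$ occurs in $G^-(\bd\lambda,\bd s)$ with coefficient $p^i$ whenever $i(2j+1)\leq D$. \fini
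\end{example}

\end{document}
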